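\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\dv}{div}
\def\SS{\mathbb{S}}
\def\OO{\mathcal{O}}
\def\EE{\mathcal{E}}
\def\LL{\mathcal{L}}
\def\WW{\mathcal{W}}
\def\cA{\mathcal{A}}
\def\cB{\mathcal{B}}
\def\cD{\mathcal{D}}
\def\XX{\mathfrak{X}}
\def\ep{\varepsilon}
\def\ls{\lesssim}
\def\p{\partial}
\def\nab{\nabla}

\title[Formation of vacuum]{The compressible viscous free boundary problem: formation of vacuum in finite time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study a three-dimensional barotropic fluid with constant viscosity coefficients. It lies between a rigid wall and a capillary free surface that encloses a cavity at constant pressure. We prove that vacuum can form in finite time, with no external force, from smooth data of constant density and arbitrarily small energy. This holds for every pressure law of polynomial growth, provided the bulk viscosity is zero or small relative to the shear viscosity. A small, slightly oblate cavity closes at a time $T$, and the density tends to zero along all but two particle paths on the free surface. Without bulk viscosity the rate is $|\log(T-t)|^{-7/12}$, independently of the pressure law. With bulk viscosity the decay is algebraic.
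\end{abstract}

\maketitle

\section{Introduction}

\subsection{Formulation in Eulerian coordinates}

Let $\OO\subset\mathbb R^3$ be a smooth bounded domain containing the origin, and let $S$ be the unit sphere. The fluid occupies
\[
\Omega(t)=\{x\in\OO:\ |x|>h(x/|x|,t)\},
\]
where $h>0$ is unknown. The free surface $\Gamma(t)=\{h(\omega,t)\omega:\omega\in S\}$ has normals
\[
N=\omega-h^{-1}\nab_S h,\qquad n=N/|N|,
\]
which point into the fluid. Its curvature is $H=\dv_\Gamma n$, so $H=2/R$ on a sphere of radius $R$. The viscous stress is
\[
\SS(u)=\mu\Big(\nab u+\nab u^T-\frac23\dv u\,I\Big)+\mu'\dv u\,I,
\]
with constants $\mu>0$ and $\mu'\ge0$. The density $\rho$, the velocity $u$ and the function $h$ satisfy
\begin{equation}\label{ns}
\begin{cases}
\p_t\rho+\dv(\rho u)=0&\text{in }\Omega(t)\\
\rho(\p_tu+u\cdot\nab u)+\nab P(\rho)=\dv\SS(u)&\text{in }\Omega(t)\\
\p_th=u\cdot N&\text{on }\Gamma(t)\\
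(\SS(u)-P(\rho)I)n=(\sigma H-p_{atm})n&\text{on }\Gamma(t)\\
u=0&\text{on }\p\OO.
\end{cases}
\end{equation}
Here $\sigma>0$ is the surface tension and $p_{atm}$ is the constant pressure in the cavity. We assume only that $P\in C^1(0,\infty)$ and that, for some $C,\gamma>0$,
\begin{equation}\label{growth}
|P(\rho)|+\rho|P'(\rho)|\le C(\rho^\gamma+\rho^{-\gamma}).
\end{equation}
All isothermal and polytropic laws are included. We write $\Pi=P(\rho)-p_{atm}$.

\subsection{The round cavity}

After multiplying time, velocity, density and pressure by constants, we may assume that $2\mu=\sigma=1$. We do so in all proofs, and we set $\kappa=\mu'/(2\mu)$.

If inertia and $\Pi$ are neglected, a round cavity of radius $R$ shrinks with unit speed. The velocity is $U_0(x/R)$, where
\begin{equation}\label{U0}
U_0(y)=-\frac{y}{|y|^3},\qquad \SS(U_0)=\nab U_0=\frac1{|y|^3}\Big(\frac{3\,y\otimes y}{|y|^2}-I\Big).
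\end{equation}
The gradient of this flow is not integrable in time up to the collapse, but its divergence vanishes, so it leaves the density unchanged. We will show that a slight flattening of the cavity persists long enough to make the divergence non-integrable too. The flattening is described by
\[
Y(\omega)=\tfrac12(3\omega_3^2-1).
\]

\subsection{Reformulation in rescaled coordinates}

Let $\langle\cdot\rangle$ denote the mean over $S$, and write $h=R(t)(1+\eta)$ with $\langle\eta\rangle=0$. Put
\[
E=\{|z|>1\},\qquad E_\eta=\{|y|>1+\eta(y/|y|)\},\qquad E^R=E\cap R^{-1}\OO .
\]
For $f$ on $S$, let $\EE f$ be its decaying harmonic extension to $E$, multiplied by a fixed radial cutoff that equals $1$ near $S$ and vanishes for $|z|\ge3/2$. As in \cite{B,JTW}, we fix the domain by means of
\[
\Theta=\Theta_\eta:E\to E_\eta,\qquad \Theta(z)=(1+\EE\eta(z))z .
\]
A function $f$ on $\Omega(t)$ corresponds to $\hat f(z)=f(R\Theta(z))$ on $E^R$. We use the logarithmic time $s$, defined by
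\[
R=R_0e^{-s},\qquad dt=k(s)R\,ds .
\]
The kinematic condition then reads
\begin{equation}\label{kin}
\p_s\eta=1+\eta+k\,\hat u\cdot N,\qquad k=-1/\langle\hat u\cdot N\rangle .
\end{equation}

It is convenient to write surface tension as a bulk stress. Let $\tilde n=(\EE n)\circ\Theta^{-1}$ and
\begin{equation}\label{M}
(M_\eta)_{ij}=\delta_{ij}\dv\tilde n-\p_i\tilde n_j\quad\text{in }E_\eta,\qquad M(x,t)=R^{-1}M_\eta(x/R).
\end{equation}
Then $\dv M=0$, and $Mn=Hn$ on $\Gamma$ because $|\tilde n|=1$ there. Let $\dot u$ be the material derivative of $u$. The momentum equation and the dynamic boundary condition together say that
\begin{equation}\label{weak}
\int_{\Omega(t)}\rho\dot u\cdot\phi+\int_{\Omega(t)}(\SS(u)-\Pi I-M):\nab\phi=0
\end{equation}
for all $\phi\in H^1(\Omega(t))$ that vanish on $\p\OO$.

\section{Main results and discussion}

\subsection{Previous work}

Local solvability of the compressible capillary problem goes back to Solonnikov and Tani \cite{ST}. Jang, Tice and Wang \cite{JTW} developed a local theory for two fluid layers, uniformly in the surface tension, and proved global existence near stable equilibria in \cite{JTW2}. The system \eqref{ns} is the one-fluid case of their equations, with a closed free surface and no gravity. These theories require a positive lower bound on the density, and away from equilibrium they maintain it only for a short time.

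Whether a fluid with constant viscosities can lose this bound in finite time is an old question. In one dimension it cannot: see Kazhikhov and Shelukhin \cite{KS} for regular solutions, and Hoff and Smoller \cite{HS} for the non-formation of vacuum states in weak solutions. Xin and Yuan \cite{XY} gave an extension to radial flows, and Novotn\'y and Pokorn\'y \cite{NP} studied the vacuum set of general weak solutions. Vacuum formation has recently been obtained for radial flows in models with density-dependent viscosity \cite{HL,VT}. For constant viscosities, Merle, Rapha\"el, Rodnianski and Szeftel \cite{MRRS} constructed implosions, in which the density becomes infinite. We know of no earlier strong solution of an unforced barotropic system with constant viscosities in which a positive density reaches zero in finite time.

Splash singularities of viscous incompressible free surfaces were constructed in \cite{CCFGG,CS} and, with surface tension, by Giga and Gu \cite{GG}. Luo and Yang \cite{LY} treat cavity collapse for the Euler equations. The flow \eqref{U0} is classical in the theory of sintering \cite{F}. For incompressible fluids, small perturbations of a spherical bubble were studied by Prosperetti \cite{P}, and shrinking planar pores by Hopper \cite{Hop} and Crowdy \cite{Cr}.

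\subsection{Formation of vacuum}

For $j=1,2,3$ let $X_j=W^{j-1/6,6}(S)$, with norm $\|\cdot\|_j$. A solution of \eqref{ns} on $[0,T)$ is called \emph{strong} if, on each compact subinterval,
\[
h\in H^1_tX_2\cap L^2_tX_3,\quad \log\rho\in L^\infty_tW^{1,6},\quad u\in L^\infty_tW^{1,6}\cap L^2_tW^{2,6},\quad \p_tu\in L^2_tL^6 .
\]
Such a solution has a continuous positive density and unique particle paths.

We call a set, function or vector field \emph{symmetric} if it is invariant under the three coordinate reflections and the exchange $x_1\leftrightarrow x_2$.

\begin{thm}\label{main}
Let $\OO$ be symmetric and let $P$ satisfy \eqref{growth}. There is $\ep>0$ with the following property. Given $0\le\mu'\le\ep\mu$, $0<a_0\le\ep$ and $K>0$, there is $R_*>0$ such that the conclusions below hold for all symmetric data satisfying
\begin{gather}
h_0=R_0(1-a_0Y+\zeta_0),\quad 0<R_0\le R_*,\quad \langle\zeta_0\rangle=\langle\zeta_0Y\rangle=0,\quad\|\zeta_0\|_3\le a_0^{7/4},\label{data1}\\
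\|\log\rho_0\|_{L^\infty}+\|\nab\rho_0\|_{L^6}+\|\dv\SS(u_0)\|_{L^2}\le K,\label{data2}
\end{gather}
where $u_0\in H^2(\Omega(0))$ obeys the last two conditions in \eqref{ns}.
\begin{enumerate}
\item There is a unique strong solution on an interval $[0,T)$ with $T<\infty$, and $h(\cdot,t)$ is comparable to $T-t$.
\item Let $\varrho(t)$ be the density along the path of any particle of $\Gamma(t)$ that is not on the $x_3$-axis. Then $\varrho(t)\to0$ as $t\to T$. If $\mu'=0$, then
\begin{equation}\label{rate0}
\lim_{t\to T}|\log(T-t)|^{7/12}\varrho(t)\ \text{ exists in }(0,\infty).
\end{equation}
If $\mu'>0$, then every limit point of $\log\varrho(t)/\log(T-t)$ is positive and of the form
\begin{equation}\label{rate1}
\frac{7\mu'}{32\mu}+O\big((\mu'/\mu)^{3/2}\big).
\end{equation}
For the two particles of $\Gamma(t)$ on the $x_3$-axis, these statements hold for $\varrho^{-1/2}$.
\item As $t\to T$, the density converges locally uniformly in $\overline\OO\setminus\{0\}$ to a positive continuous function $\rho_T$. As $r\to0$ we have $\rho_T(re_1)\to0$ and $\rho_T(re_3)\to\infty$. If $\mu'=0$, these values are comparable to $|\log r|^{-7/12}$ and $|\log r|^{7/6}$, respectively.
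\end{enumerate}
\end{thm}

\begin{remark}
For an example, take $\zeta_0=0$ and $\rho_0$ constant, and let $u_0$ solve $\dv\SS(u_0)=0$ with the boundary conditions in \eqref{ns}. These data are $C^\infty$, and $K$ does not depend on $R_0$. If $P(\rho_0)=p_{atm}$, then Lemma \ref{korn} gives $\|u_0\|_{H^1}^2\ls\|M\|_{L^2}^2\ls R_0$. The energy relative to the state of rest is then as small as we wish. The theorem also shows that the conclusions persist under small compatible symmetric perturbations of these data.
\end{remark}

\begin{remark}
The case $\mu'=0$ is Stokes' hypothesis for the viscous stress. We do not treat large $\mu'/\mu$, and we do not discuss regularity beyond the strong class. The vacuum appears at the point where the cavity closes, and the free surface is essential. The corresponding question for a fluid that fills a fixed smooth domain is not settled here.
\end{remark}

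The proof has three ingredients.

\smallskip
\noindent{\bf The quasi-static flow.}
Near a small cavity, viscosity and surface tension dominate. They give an autonomous equation for $\eta$, which we study in Section \ref{sec_ext}. If $\eta\approx-aY$, then to leading order
\[
a'=\frac{3\mu'}{9\mu'+8\mu}\,a-\frac97a^2,\qquad R\dv u=-\frac32aY\quad\text{on }\Gamma .
\]
Thus $Y$ is a neutral mode exactly when $\mu'=0$. In that case $a\sim7/(9s)$, which is not integrable, and the fluid at the equator expands without bound. Neutral modes produce logarithmic corrections in a similar way for the semilinear heat equation \cite{FK}.

\smallskip
\noindent{\bf Inertia and pressure.}
The density is bounded neither above nor below, but it varies by at most a small power of $R$. We combine elliptic bounds that are uniform in $R$ (Section \ref{sec_perf}) with Hoff's method \cite{H} of estimating $\dot u$. This shows that inertia and pressure perturb the rescaled flow by a positive power of $R$.

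\smallskip
\noindent{\bf The fixed point.}
In Section \ref{sec_fix} we construct the solution on all of $0\le s<\infty$ at once, so no continuation criterion is needed. Section \ref{sec_vac} derives the behavior of the density.

\subsection{Definitions and terminology}

A \emph{universal} constant may depend on $\OO$, $P$ and $p_{atm}$, but not on $\kappa,\ep,a_0,K,R_0$. We write $A\ls B$ or $A=O(B)$ for bounds with universal constants. Constants $C_K$ may also depend on $K$. We fix a small universal $\delta>0$ and always assume that $0\le\kappa\le\delta$ and $\|\eta\|_2\le\delta$.

The space $X_j$ is the trace space of $W^{j,6}$, and $\EE:X_j\to W^{j,6}(E)$ is bounded. In particular $\Theta$ is a $C^1$ diffeomorphism close to the identity. The space $X_1$ is an algebra, so the Leibniz rule gives
\begin{equation}\label{tame}
\|fg\|_2\ls\|f\|_1\|g\|_2+\|f\|_2\|g\|_1 .
\end{equation}
Every symmetric function on $S$ has the form $f=\langle f\rangle+f_YY+f^\perp$, where $f_Y\in\mathbb R$ and $f^\perp$ contains only harmonics of degree at least $4$.

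For $V$ on $E$ or $E^R$ and $j=1,2$, we put $[V]_j=\|\nab V\|_{W^{j-1,6}}$. Then $\|\nab V\|_{L^\infty}\ls[V]_2$, and for $w$ on $\Omega$ we have, up to universal factors,
\begin{equation}\label{scal}
[\hat w]_1\simeq R^{1/2}\|\nab w\|_{L^6},\qquad[\hat w]_2\simeq R^{1/2}\|\nab w\|_{L^6}+R^{3/2}\|\nab^2w\|_{L^6}.
\end{equation}
Symmetric vector fields are odd. For them, the inequalities of Poincar\'e and Morrey give
\begin{equation}\label{odd}
\|V|_S\|_j\ls[V]_j,\qquad|V(z)|\ls|z|^{1/2}[V]_1 .
\end{equation}
Finally, $\dot H^1$ is the space of $L^6$ fields with gradient in $L^2$, and $\WW_j\subset\dot H^1(E)$ has the norm $\|\nab V\|_{L^2}+[V]_j$.

\section{The exterior Lam\'e problem}\label{sec_ext}

By Lemma \ref{korn} there is a unique $U[\eta]\in\dot H^1(E_\eta)$ such that
\begin{equation}\label{ext}
\int_{E_\eta}(\SS(U[\eta])-M_\eta):\nab\phi=0\qquad\text{for all }\phi\in\dot H^1(E_\eta).
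\end{equation}
In other words, $\dv\SS(U)=0$ in $E_\eta$ and $\SS(U)N=HN$ on $\p E_\eta$. We set
\[
\hat U[\eta]=U[\eta]\circ\Theta,\qquad\Phi(\eta)=\hat U[\eta]|_S\cdot N .
\]
Note that $U[0]=U_0$ and $\Phi(0)=-1$.

\subsection{Dependence on the shape}

\begin{prop}\label{analytic}
The maps $\hat U[\eta]\in\WW_1$ and $\Phi(\eta)\in X_1$ are analytic in $(\kappa,\eta)\in\mathbb R\times X_2$. There is a bounded linear map $U_1:X_3\to\WW_2$ such that
\begin{equation}\label{rem}
\|\hat U[\eta]-U_0\circ\Theta-U_1[\eta]\|_{\WW_2}+\|\Phi(\eta)+1-\Phi'(0)\eta\|_2\ls\|\eta\|_2\|\eta\|_3 .
\end{equation}
Moreover,
\begin{equation}\label{far}
|\nab^mU[\eta](y)|\ls|y|^{-1/2-m}\qquad\text{for }|y|\ge2,\ m\le2 .
\end{equation}
\end{prop}

\begin{proof}
Let $j\in\{1,2\}$ and $F\in L^2\cap W^{j-1,6}(E)$. The solution of $\int_E(\SS(V)-F):\nab\phi=0$ is bounded in $\WW_j$ by the norm of $F$. To see this, sum the local estimates of Appendix \ref{app_ell}, using the energy bound and $\ell^2\subset\ell^6$.

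The pullback of \eqref{ext} has coefficients that are analytic in $\kappa$ and $\nab\Theta$. Multiplication by a $W^{1,6}$ function is bounded on $L^2\cap W^{j-1,6}$. A Neumann series therefore gives
\[
\hat U[\eta]=\mathcal T(\kappa,\eta)\,n,
\]
where $\mathcal T$ is analytic in $(\kappa,\eta)\in\mathbb R\times X_2$ with values in the bounded operators $X_j\to\WW_j$. The normals $n,N\in X_1$ are analytic in $\eta\in X_2$, and the first assertion follows.

By \eqref{tame}, both normals equal $\omega-\nab_S\eta+O(\|\eta\|_2\|\eta\|_3)$ in $X_2$. The map $\eta\mapsto U_0\circ\Theta$ is smooth from $X_2$ to $\WW_2$. This proves the bound on $\hat U$ in \eqref{rem}. The bound on $\Phi$ follows from \eqref{tame} and the identity $\Phi+1=(\hat U-U_0)\cdot N$. Finally, \eqref{far} follows from $\|U\|_{L^6}\ls1$ and interior estimates.
\end{proof}

\subsection{Expansion about the sphere}

Put $\LL=I+\Phi'(0)$, and let $\nu=(3\kappa-1)/(6\kappa+1)\in[-1,0]$ be the Poisson ratio of $\SS$.

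\begin{prop}\label{coeff}
The following hold.
\begin{enumerate}
\item On harmonics of degree $l\ge2$, $\LL$ is multiplication by
\begin{equation}\label{lam}
\lambda_l=\frac3{l+2}-\frac{(l-1)^2}{l+2}\cdot\frac{2l^2+4l+1-\nu(2l^2+5l+1)}{l^2+l+1-\nu(2l+1)} .
\end{equation}
In particular $\beta:=\lambda_2=3\kappa/(9\kappa+4)$, and $\lambda_l\le-1$ for $l\ge4$.
\item On $S$, the tangential part of $U_1[Y]$ is $q_1\nab_SY$, and $\dv U_1[Y]=q_2Y$. Here $q_1=\frac12+O(\kappa)$ and $q_2=\frac32+O(\kappa)$.
\item The number $c=\big(\frac12\Phi''(0)(Y,Y)\big)_Y$ equals $\frac97+O(\kappa)$.
\end{enumerate}
\end{prop}

\begin{proof}
Step 1 -- Explicit solutions.
Let $Y_l$ be a harmonic of degree $l$, and let $V=A(r)Y_l\,\omega+B(r)\nab_SY_l$. With $\tau$ denoting tangential directions, we have
\begin{align*}
\dv V&=\Big(A'+\frac{2A-l(l+1)B}r\Big)Y_l, &
\SS_{rr}&=A'Y_l+(\kappa-\tfrac13)\dv V,\\
\SS_{r\tau}&=\frac12\Big(B'+\frac{A-B}r\Big)\nab_SY_l, &
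\SS_{\tau\tau}&=\frac Br\nab_S^2Y_l+\Big(\frac ArY_l+(\kappa-\tfrac13)\dv V\Big)I .
\end{align*}
The classical decaying solutions of $\dv\SS(V)=0$ (see \cite{Lu}) are
\begin{equation}\label{AB}
A=C_1l(l+3-4\nu)r^{-l}-C_2(l+1)r^{-l-2},\qquad B=C_1(4-4\nu-l)r^{-l}+C_2r^{-l-2}.
\end{equation}
Their traction on $S$ is $\SS(V)\omega=pY_l\,\omega+q\nab_SY_l$, where
\begin{equation}\label{pq}
p=-C_1l(l^2+3l-2\nu)+C_2(l+1)(l+2),\qquad q=C_1(l^2-2+2\nu)-C_2(l+2).
\end{equation}

For $\eta=\theta Y_l$ we have, up to $O(\theta^3)$,
\[
N=\omega-\theta\nab_SY_l+\theta^2Y_l\nab_SY_l,\qquad H=2-\theta(\Delta_S+2)Y_l+2\theta^2Y_l(Y_l+\Delta_SY_l).
\]
We will choose $V_1,V_2$ among finite sums of the fields \eqref{AB} and multiples of $U_0$, so that $U_0+\theta V_1+\theta^2V_2$ satisfies $\SS N=HN$ on $r=1+\theta Y_l$ up to $O(\theta^3)$. By Lemma \ref{korn}, this field then differs from $U[\theta Y_l]$ by $O(\theta^3)$ in $\dot H^1$. The same holds at first order, so the formal expansion gives the true Taylor coefficients. In particular $V_1=U_1[Y_l]$.

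Step 2 -- First order.
For $U_0$ we have $\SS_{rr}=2r^{-3}$ and $\SS_{\tau\tau}=-r^{-3}I$. The terms of order $\theta$ therefore require $p=l^2+l+4$ and $q=-3$. Solving \eqref{pq}, we find
\[
C_1=-\frac{(l-1)^2}{2(l^2+l+1-\nu(2l+1))},\qquad C_2=\frac{3+C_1(l^2-2+2\nu)}{l+2}.
\]
Since $\Phi'(0)Y_l=(A(1)+2)Y_l$, we get \eqref{lam}. The last fraction in \eqref{lam} is at least $1$ when $\nu\le0$, which gives $\lambda_l\le-1$ for $l\ge4$.

By analyticity in $\kappa$, it is enough to compute $q_1,q_2,c$ for $\kappa=0$, that is, for $\nu=-1$. With $Y_l=Y$ we have $C_1=-\frac1{24}$ and $C_2=\frac34$. Thus
\[
A=-\tfrac34r^{-2}-\tfrac94r^{-4},\qquad B=-\tfrac14r^{-2}+\tfrac34r^{-4},\qquad\dv V_1=\tfrac32r^{-3}Y,
\]
which proves (2). The stress $\SS^1$ of $V_1$ is given by
\[
\SS^1_{rr}=(r^{-3}+9r^{-5})Y,\qquad\SS^1_{r\tau}=-3r^{-5}\nab_SY,\qquad\SS^1_{\tau\tau}|_{r=1}=\tfrac12\nab_S^2Y-\tfrac72YI .
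\]

Step 3 -- Second order.
Now $H=2+4\theta Y-10\theta^2Y^2+O(\theta^3)$. On $r=1+\theta Y$, the total stress satisfies
\[
\SS_{\tau\tau}-HI=-3I+\theta\big(\tfrac12\nab_S^2Y-\tfrac92YI\big)+O(\theta^2).
\]
Let $\SS^2$ be the stress of $V_2$ on $S$. The radial and tangential terms of order $\theta^2$ in $\SS N=HN$ are
\begin{gather*}
\SS^2_{rr}-48Y^2+12Y^2+3|\nab_SY|^2=-10Y^2,\\
\SS^2_{r\tau}+15Y\nab_SY-3Y\nab_SY-\big(\tfrac12\nab_S^2Y-\tfrac92YI\big)\nab_SY=0 .
\end{gather*}
Hence
\[
\SS^2_{rr}=26Y^2-3|\nab_SY|^2,\qquad\SS^2_{r\tau}=\nab_S\big(-\tfrac{33}4Y^2+\tfrac14|\nab_SY|^2\big).
\]
These data contain only the degrees $0,2,4$, and they determine $V_2$.

We have $(Y^2)_Y=\frac27$. Since $|\nab_SY|^2=\frac12\Delta_S(Y^2)+6Y^2$, we also have $(|\nab_SY|^2)_Y=\frac67$. So the part of $V_2$ of degree two has $p=\frac27\cdot17$ and $q=-\frac27\cdot\frac{15}2$. For $l=2$ and $\nu=-1$, formulas \eqref{AB} and \eqref{pq} give $A(1)=-\frac34p-\frac32q$, which equals $-\frac37$ here.

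The coefficient of $\theta^2$ in $\Phi(\theta Y)$ is
\[
V_2\cdot\omega+\big(\tfrac{21}2-3\big)Y^2-\tfrac12|\nab_SY|^2 .
\]
Therefore $c=-\frac37+\frac{15}7-\frac37=\frac97$.
\end{proof}

\subsection{The linearized shape equation}

Let $I_j=[j,j+1]$ for integers $j\ge0$, and write
\[
\|\zeta\|_{I_j}=\|\zeta\|_{H^1(I_j;X_2)}+\|\zeta\|_{L^2(I_j;X_3)} .
\]

\begin{lem}\label{maxreg}
Let $\zeta_0\in X_3$ and $g\in L^2_{loc}([0,\infty);X_2)$ contain only harmonics of degree at least $4$. The solution of $\p_s\zeta=\LL\zeta+g$ with $\zeta(0)=\zeta_0$ satisfies
\[
\|\zeta\|_{I_j}\ls e^{-j/2}\|\zeta_0\|_3+\sum_{i\le j}e^{-(j-i)/2}\|g\|_{L^2(I_i;X_2)} .
\]
\end{lem}

\begin{proof}
The operator $D=(\frac14-\Delta_S)^{1/2}-\frac12$ multiplies harmonics of degree $l$ by $l$. Its negative generates a bounded analytic semigroup on $W^{1,6}(S)$, with domain $W^{2,6}(S)$.

We use two standard facts. First, the generator of an analytic semigroup has maximal $L^p$ regularity on the real interpolation spaces of indices $(\theta,p)$ between the base space and its domain \cite{DG}. Second, maximal $L^p$ regularity is independent of $p\in(1,\infty)$, and it holds on the half-line if the semigroup decays exponentially \cite{Do}. Since $X_2=(W^{1,6},W^{2,6})_{5/6,6}$, the operator $-D$ has maximal $L^2$ regularity on $X_2$, with domain $X_3$, on bounded intervals.

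By \eqref{lam}, $\LL+2(1-\nu)D$ is a rational function of $D$ that is bounded at infinity and has its poles in $\operatorname{Re}l\le-\frac12$. It is thus a bounded operator, continuous in $\nu$. So $\LL$ has the same maximal regularity, and its resolvent is compact. On the subspace in question its spectrum lies in $(-\infty,-1]$. Hence $\LL+\frac12$ has maximal regularity there on the half-line, uniformly for small $\kappa$ by perturbation. We apply this separately to $\zeta_0$ and to each $g1_{I_i}$.
\end{proof}

\section{The Lam\'e problem in the container}\label{sec_perf}

\begin{prop}\label{perf}
Let $\Omega=\OO\cap RE_\eta$ with $R$ small. Suppose that $w\in H^1(\Omega)$ vanishes on $\p\OO$ and satisfies
\[
\int_\Omega(\SS(w)-F):\nab\phi=\int_\Omega f\cdot\phi
\]
for all $\phi\in H^1(\Omega)$ vanishing on $\p\OO$. With $Z=\|F\|_{L^6}+\|f\|_{L^2}$, we have
\[
\|\nab w\|_{L^6}\ls Z,\qquad\|\nab^2w\|_{L^6}\ls R^{-1}Z+\|\nab F\|_{L^6}+\|f\|_{L^6}.
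\]
\end{prop}

\begin{proof}
Extend $F$ and $f$ by zero, and let $w_0$ solve the corresponding Dirichlet problem in $\OO$. Then $\|\nab w_0\|_{L^6(\OO)}\ls Z$. The difference $w_1=w-w_0$ satisfies
\[
\int_\Omega\SS(w_1):\nab\phi=\int_{\OO\setminus\Omega}\SS(w_0):\nab\phi\qquad\text{for }\phi\in H_0^1(\OO).
\]
We take for $\phi$ the extension of $w_1$ given by Lemma \ref{korn}, which is scale invariant. The cavity has volume $O(R^3)$, so H\"older's inequality yields $\|\nab w_1\|_{L^2}\ls RZ$.

On $\Omega\cap B_{3R}$ we apply the rescaled estimate \eqref{loc1} to $w$, using $\|\nab w\|_{L^2(\Omega\cap B_{6R})}\ls RZ$. We cover the rest of $\Omega$ by balls of radius $R/2$ whose doubles have bounded overlap and miss the cavity. On these balls $w_1$ solves the homogeneous system. By \eqref{loc1} and $\ell^2\subset\ell^6$,
\[
\|\nab w_1\|_{L^6(\Omega\setminus B_{3R})}\ls R^{-1}\|\nab w_1\|_{L^2}\ls Z .
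\]
This proves the first bound. The second follows by summing \eqref{loc2} over the same cover.
\end{proof}

\section{Construction of the solution}\label{sec_fix}

We take $\ep$ small and universal. We then take $R_0$ small in terms of $\ep$, $a_0$ and $K$. Let $\alpha$ solve
\begin{equation}\label{alpha}
\alpha'=\beta\alpha-c\alpha^2,\qquad\alpha(0)=a_0 .
\end{equation}
Then $0<\alpha\le\ep$ and $|\alpha'|\le2\ep\alpha$. Throughout this section $R=R_0e^{-s}$. We fix a radial cutoff $\chi\in C_c^\infty(\OO)$ that equals $1$ near the origin.

\subsection{The set of approximate flows}

Consider symmetric triples $(\eta,k,v)$, defined for $s\ge0$, of the following form. The shape is $\eta=-a(s)Y+\zeta$, with $\zeta=\zeta^\perp$, $a(0)=a_0$ and $\zeta(0)=\zeta_0$. The factor $k(s)$ is a scalar. The vector field $v(\cdot,s)$ lives on $E^R$ and vanishes on $R^{-1}\p\OO$; it will turn out to be $k\hat u$.

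Let $\XX$ be the set of such triples that satisfy, for almost all $s$ and all $j$,
\begin{gather}
|a-\alpha|\le\alpha^{4/3},\qquad|a'|\le\alpha,\qquad\|\zeta\|_{I_j}\le\alpha(j)^{3/2},\qquad\tfrac12\le k\le2,\label{X1}\\
[v-U_0]_1\le\sqrt\ep,\qquad\int_{I_j}[v-U_0]_2^2\,ds\le\ep,\qquad\|\nab v\|_{L^3}\le R^{-1/4}.\label{X2}
\end{gather}
This set is convex. It contains the triple with $a=\alpha$, $\zeta=e^{-s}\zeta_0$, $k=1$ and $v=\chi(Rz)U_0$. Extending $v$ by zero, we give $\XX$ the weak topology of $L^2_{loc}$, in which it is compact and metrizable.

Fix $(\eta,k,v)\in\XX$. It defines a time $t=\int_0^skR$, a final time $T=\int_0^\infty kR$, and domains $\Omega(t)=\OO\cap RE_\eta$. Note that
\begin{equation}\label{Tt}
R/2\le T-t\le2R .
\end{equation}
We define a velocity $b$ on $\Omega(t)$ by
\begin{equation}\label{b}
k\hat b=v+\EE(\p_s\eta-1-\eta-v\cdot N)\,z .
\end{equation}
Since $\omega\cdot N=1$, we have $\p_th=b\cdot N$, so the flow of $b$ carries $\Omega(0)$ onto $\Omega(t)$.

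In this section a dot means $\p_t+b\cdot\nab$. In the fixed coordinates this operator is $(kR)^{-1}(\p_s+W\cdot\nab)$, where
\begin{equation}\label{W}
W=(\nab\Theta)^{-1}\big(v+\Theta-\EE(1+\eta+v\cdot N)\,z\big).
\end{equation}
The term $\p_s\eta$ has cancelled. By \eqref{odd} and \eqref{X2}, $|W|\ls|z|$ uniformly in $s$.

Put
\[
d(s)=\|\eta\|_3+\|\p_s\eta\|_2+[v-U_0]_2,\qquad\text{so that}\qquad\int_{I_j}d^2\,ds\ls\ep .
\]
On $S$ we have $1+v\cdot N=(v-U_0)\cdot N$, so \eqref{tame} gives $[k\hat b-U_0]_2\ls d$. With $b_0=U_0(x/R)$, it follows that
\begin{gather}
R\|\nab(kb-b_0)\|_{L^\infty}+R^{3/2}\|\nab^2(kb-b_0)\|_{L^6}\ls d,\label{b1}\\
R^{1/2}\|\nab b\|_{L^6}+R^{1/4}\|\nab b\|_{L^3}\ls1+d .\label{b2}
\end{gather}

The tensor $R\hat M$ is supported in $|z|\le3/2$ and is bilinear in $\nab\EE n$ and $(\nab\Theta)^{-1}$. It is therefore $O(1)$ in $L^6$, and its first derivatives in $z$ and $s$ are $O(1+d)$ in $L^6$. Using \eqref{W} and scaling, we obtain
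\begin{equation}\label{Mest}
\|M\|_{L^3}\ls1,\qquad\|\dot M\|_{L^2}\ls(1+d)R^{-1/2}.
\end{equation}

\subsection{The transport problem}

Let $\rho$ solve $\p_t\rho+\dv(\rho b)=0$ with $\rho(0)=\rho_0$. We write $\Lambda$ for any function $C_Ke^{C\sqrt\ep\,s}$ with $C$ universal. Only finitely many such functions occur, so we may assume that $C\sqrt\ep\le1/10$ in each.

\begin{lem}\label{dens}
We have
\[
\|\rho\|_{L^\infty}+\|\rho^{-1}\|_{L^\infty}+\|\Pi\|_{L^\infty}+\|\rho P'(\rho)\|_{L^\infty}+R\|\nab\Pi\|_{L^6}\le\Lambda .
\]
\end{lem}

\begin{proof}
Along the flow, $\frac d{ds}\log\rho=-R\dv(kb-b_0)=O(d)$. Also $\int_0^sd\ls\sqrt\ep(1+s)$. Together with \eqref{growth}, this gives the pointwise bounds.

By \eqref{U0}, the eigenvalues of $-R\nab b_0$ are at most $1+O(d)$ in $\Omega(t)$. Differentiating the transport equation and using \eqref{b1}, we get
\[
\frac d{ds}\|\nab\log\rho\|_{L^6}\le(1+Cd)\|\nab\log\rho\|_{L^6}+CdR^{-1/2}.
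\]
Since $R'=-R$, Gronwall's inequality gives $R\|\nab\log\rho\|_{L^6}\le\Lambda$. Finally, $\nab\Pi=\rho P'(\rho)\nab\log\rho$.
\end{proof}

\subsection{The momentum equation}

With $b$, $\rho$ and $\Omega(t)$ given, \eqref{weak} is a linear problem for $u$.

\begin{prop}\label{mom}
This problem has a unique solution with $u(0)=u_0$ and $u=0$ on $\p\OO$, and the solution has the regularity required of a strong solution. The remainder $w=u-\chi\,U[\eta](\cdot/R)$ satisfies
\begin{equation}\label{west}
\sup_{I_j}[\hat w]_1+\Big(\int_{I_j}[\hat w]_2^2\,ds\Big)^{1/2}\le\alpha(j)^3e^{-j/4},\qquad\|\nab w\|_{L^6}\le C_Ke^{s/6}.
\end{equation}
\end{prop}

\begin{proof}
Step 1 -- Existence.
Let $F=\Pi I+M$. We work on a compact subinterval of $[0,T)$, in the Lagrangian coordinates of $b$. There \eqref{weak} takes the form
\[
\int_{\Omega(0)}\rho_0\,\p_t\tilde u\cdot\phi+\int_{\Omega(0)}(\mathbb A\nab\tilde u-\tilde F):\nab\phi=0 .
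\]
The tensor $\mathbb A\in H^1_tL^\infty$ defines a symmetric coercive form, and $\tilde F\in H^1_tL^2$ by \eqref{Mest}.

We use a Galerkin scheme whose trial spaces contain $u_0$. Testing with $\p_t\tilde u$, and integrating the $\tilde F$ term by parts in time, bounds $\tilde u$ in $L^\infty_tH^1$. Since $u_0$ satisfies the boundary conditions and $\dv M=0$, the initial acceleration satisfies
\[
\|\sqrt{\rho_0}\,\p_t\tilde u(0)\|_{L^2}\le\|\rho_0^{-1/2}(\dv\SS(u_0)-\nab P(\rho_0))\|_{L^2}\le C_K .
\]
Differentiating in time and testing with $\p_t\tilde u$ then bounds $\p_t\tilde u$ in $L^\infty_tL^2\cap L^2_tH^1$. The limit is a solution. It is unique by the basic energy estimate, and hence symmetric. Proposition \ref{perf} gives the required spatial regularity.

Step 2 -- The acceleration.
Let $\cA=\|\sqrt\rho\,\dot u\|_{L^2}$ and $\cB=\|\nab\dot u\|_{L^2}$. By \eqref{ext}, $w$ solves the problem of Proposition \ref{perf} with stress $\Pi I$ and force $f_0-\rho\dot u$. Here $f_0$ comes from the cutoff, and $|f_0|\ls1$ by \eqref{far}. Since $\|\dot u\|_{L^6}\ls\cB$, Lemma \ref{dens} and \eqref{scal} give
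\begin{equation}\label{wAB}
\|\nab w\|_{L^6}\le\Lambda(1+\cA),\qquad[\hat w]_2\le\Lambda R^{1/2}(1+\cA+R\cB).
\end{equation}

In Eulerian variables, the energy identity of the differentiated equation implies
\[
\frac12\frac d{dt}\cA^2+\int\SS(\dot u):\nab\dot u\ls\int\big(|\nab b|(|\nab u|+|F|)+|\dot F|\big)|\nab\dot u| .
\]
The fields $\nab(u-w)$ and $M$ are $O(1)$ in $L^3$, and we pair them with $\nab b\in L^6$. We pair $\nab w$ and $\Pi$ with $\nab b\in L^3$, and we treat $\dot\Pi=-\rho P'(\rho)\dv b$ in the same way. Using \eqref{b2}, \eqref{Mest}, \eqref{wAB}, Lemma \ref{korn} and $dt=kR\,ds$, we find
\[
\frac d{ds}\cA^2+\frac1CR\cB^2\ls(1+d)^2\big(1+\Lambda R^{1/2}(1+\cA^2)\big).
\]
The integral of $(1+d)^2\Lambda R^{1/2}$ over $(0,\infty)$ is at most $C_K$. Therefore
\[
\cA^2(s)+\int_0^sR\cB^2\le C_K(1+s).
\]

Step 3 -- Conclusion.
Inserting this in \eqref{wAB} gives the second bound in \eqref{west}. It also bounds the left side of the first by $C_KR_0^{1/2}e^{-j/3}$. Since $\alpha(j)\ge a_0e^{-2\ep j}$, it suffices to have $6\ep\le1/12$ and $C_KR_0^{1/2}\le a_0^3$.
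\end{proof}

\subsection{The shape equation}

Let $V=\hat u|_S\cdot N=\Phi(\eta)+\hat w\cdot N$. We set
\[
k^*=-1/\langle V\rangle,\qquad v^*=k^*\hat u,\qquad G=1+\eta+k^*V-\LL\eta .
\]
The function $G$ is symmetric and has mean zero. We define $\eta^*=-a^*Y+\zeta^*$ by the linear equations
\begin{equation}\label{new}
\p_s\zeta^*=\LL\zeta^*+G^\perp,\qquad(a^*)'=\beta a^*-G_Y-2c\alpha(a^*-a),
\end{equation}
with initial values $\zeta_0$ and $a_0$.

\begin{prop}\label{into}
The triple $(\eta^*,k^*,v^*)$ belongs to $\XX$. Moreover,
\begin{equation}\label{impr}
|a^*-\alpha|\ls\alpha^{3/2},\qquad|k^*-1|\ls\alpha^2 .
\end{equation}
\end{prop}

\begin{proof}
By \eqref{X1}, $\|\eta\|_2\ls\alpha$ and $\|\zeta\|_2\ls\alpha^{3/2}$ for every $s$. Since $\langle\Phi'(0)\eta\rangle=0$, Proposition \ref{analytic} and \eqref{west} give $k^*=1+O(\alpha^2)$. Next we write
\[
G=(k^*-1)V+\big(\Phi(\eta)+1-\Phi'(0)\eta\big)+\hat w\cdot N .
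\]
From \eqref{tame}, \eqref{rem} and \eqref{west} we get $\|G\|_{L^2(I_j;X_2)}\ls\alpha(j)^2$. Since $|\alpha'|\le2\ep\alpha$, Lemma \ref{maxreg} and \eqref{data1} yield
\[
\|\zeta^*\|_{I_j}\ls\alpha(j)^{7/4}.
\]

We have $V_Y=O(\alpha)$. Taylor's formula for $\Phi:X_2\to X_1$ therefore gives $G_Y=ca^2+O(\alpha^{5/2})$. Hence $\vartheta=a^*-\alpha$ satisfies $\vartheta(0)=0$ and
\[
\vartheta'-(\beta-2c\alpha)\vartheta=-c(a-\alpha)^2+O(\alpha^{5/2})=O(\alpha^{5/2}).
\]
On the other hand, \eqref{alpha} implies
\[
(\alpha^{3/2})'-(\beta-2c\alpha)\alpha^{3/2}=\tfrac12(\beta+c\alpha)\alpha^{3/2}\ge\tfrac c2\alpha^{5/2}.
\]
By comparison, $|\vartheta|\ls\alpha^{3/2}$. It follows that $|(a^*)'|\ls\ep\alpha$. So \eqref{X1} holds for the new triple when $\ep$ is small.

By Proposition \ref{analytic} and \eqref{west}, $[v^*-U_0]_1$ and the $L^2(I_j)$ norms of $[v^*-U_0]_2$ are $O(\ep+R_0)$. The term $R_0$ accounts for the cutoff. Finally,
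\[
\|\nab v^*\|_{L^3}\ls1+\|\nab w\|_{L^6}\le C_Ke^{s/6}.
\]
These bounds imply \eqref{X2} when $\ep$, and then $R_0$, are small.
\end{proof}

\subsection{Fixed point}

\begin{thm}\label{fix}
The map $(\eta,k,v)\mapsto(\eta^*,k^*,v^*)$ has a fixed point in $\XX$. The corresponding triple $(\rho,u,h)$ is a strong solution of \eqref{ns} on $[0,T)$.
\end{thm}

\begin{proof}
By the Schauder--Tychonoff theorem, the first assertion follows from sequential continuity. Let $(\eta_m,k_m,v_m)\rightharpoonup(\eta,k,v)$ in $\XX$, and restrict $s$ to a bounded interval. By \eqref{X1} and compactness, $\eta_m\to\eta$ in $C_sX_2$. Thus $\hat M_m\to\hat M$ in $C_sL^6$, and $k_m\hat b_m\rightharpoonup k\hat b$.

The functions $\log\hat\rho_m$ and $\hat u_m$ are bounded in $L^\infty_sW^{1,6}$. By \eqref{W}, their $s$-derivatives are bounded in $L^2_sL^6$. So they converge uniformly along a subsequence. The fields $\hat u_m$ are also bounded in $L^2_sW^{2,6}$, and hence they converge in $L^2_sW^{1,6}$.

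In the time variable $s$ the two linear equations are
\[
\p_s\rho+R\dv(\rho\,kb)=0,\qquad\int\rho(\p_su+R\,kb\cdot\nab u)\cdot\phi+kR\int(\SS(u)-F):\nab\phi=0 .
\]
Each term has at most one factor that fails to converge strongly, so we may pass to the limit. By uniqueness, the limits are the density and velocity attached to $(\eta,k,v)$, and the whole sequence converges. Consequently $V_m$, $k_m^*$ and $v_m^*$ converge uniformly, and $G_m\rightharpoonup G$. Then \eqref{new} gives $\eta_m^*\rightharpoonup\eta^*$.

At a fixed point, \eqref{new} says that $\p_s\eta=\LL\eta+G=1+\eta+v\cdot N$. This is \eqref{kin}. The correction in \eqref{b} therefore vanishes, so $kb=ku$, and \eqref{ns} holds.
\end{proof}

\section{Formation of vacuum}\label{sec_vac}

\begin{proof}[Proof of Theorem \ref{main}]
Assertion (1) follows from Theorem \ref{fix}, \eqref{Tt} and Proposition \ref{uniq}. By \eqref{Tt} we also have $s=|\log(T-t)|+O(1)$ as $t\to T$, with a constant depending on $R_0$.

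Step 1 -- The velocity on the free surface.
By \eqref{rem}, \eqref{X1}, \eqref{west} and \eqref{impr}, the field
\[
\hat u-U_0\circ\Theta+\alpha U_1[Y]
\]
is $O(\alpha(j)^{3/2})$ in $L^2(I_j;W^{2,6}(E\cap B_2))$. Recall that $U_0$ is radial and divergence free. Also $k$, $1+\eta$ and $\Theta$ are within $O(\alpha)$ of $1$, $1$ and the identity in $C^1_z$.

Let $h(\omega(s),t)\,\omega(s)$ be the position of a particle of $\Gamma(t)$. Proposition \ref{coeff}(2) now gives
\begin{equation}\label{part}
\omega'=\frac{k\,\hat u_{\tan}}{1+\eta}=-q_1\alpha\nab_SY+\mathcal R_1,\qquad(\log\varrho)'=-kR\dv u=q_2\alpha Y+\mathcal R_2 .
\end{equation}
The size $\mathfrak e(s)=\|\mathcal R_1\|_{C^1(S)}+\|\mathcal R_2\|_{C^0(S)}$ of the errors satisfies
\begin{equation}\label{err}
\int_{I_j}\mathfrak e\,ds\ls\alpha(j)^{3/2}.
\end{equation}

Step 2 -- Drift to the equator.
The tangent field $\mathcal R_1$ is symmetric. It therefore vanishes at the poles, and its third component vanishes on the equator. Hence $|\mathcal R_1\cdot e_3|\ls\mathfrak e\,|\omega_3|(1-\omega_3^2)$, and
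\[
\omega_3'=-(3q_1\alpha+O(\mathfrak e))\,\omega_3(1-\omega_3^2).
\]
The poles are stationary. For any other particle, $\xi=\omega_3(1-\omega_3^2)^{-1/2}$ satisfies $\xi'=-(3q_1\alpha+O(\mathfrak e))\xi$. Since $3q_1$ is close to $3/2$, estimate \eqref{err} gives
\[
|\omega_3(s)|\ls|\xi(0)|\exp\Big(-\int_0^s\alpha\Big).
\]
In particular $\int_0^\infty\alpha\omega_3^2<\infty$.

Step 3 -- The rates.
Since $Y=-\frac12+\frac32\omega_3^2$, Step 2 and \eqref{part} show that
\begin{equation}\label{conv}
\log\varrho(s)+\frac{q_2}2\int_0^s\alpha-\int_0^s\mathcal R_2
\end{equation}
has a finite limit for every particle other than the poles. At the poles $Y=1$, so the same is true with $\varrho^{-1/2}$ and $-\mathcal R_2/2$ in place of $\varrho$ and $\mathcal R_2$.

If $\kappa=0$, then $q_2=\frac32$ and $\alpha=a_0/(1+\frac97a_0s)$. By \eqref{err}, $\mathfrak e$ is integrable. Moreover,
\[
\frac{q_2}2\int_0^s\alpha=\frac7{12}\log\Big(1+\frac97a_0s\Big).
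\]
This proves \eqref{rate0}.

If $\kappa>0$, then $\alpha\to\beta/c=\frac7{12}\kappa+O(\kappa^2)$, and $\limsup s^{-1}\int_0^s\mathfrak e\ls\kappa^{3/2}$. By \eqref{conv}, all limit points of $-s^{-1}\log\varrho$ equal $\frac7{16}\kappa+O(\kappa^{3/2})$. They are positive for small $\ep$. This is \eqref{rate1}, and (2) is proved.

Step 4 -- The density at time $T$.
By \eqref{far} and \eqref{west}, $\|u\|_{L^\infty}$ is integrable on $(0,T)$, and so is $\|\nab u\|_{L^\infty(|x|>r)}$ for each $r>0$. Integrating the continuity equation along characteristics, we see that $\log\rho$ converges locally uniformly in $\overline\OO\setminus\{0\}$.

Let $e=e_1$ or $e=e_3$. By symmetry, the flow preserves the ray through $e$. For large $s_1$, consider the particle located at $3R(s_1)e$ at time $s_1$. Write its position as $Rr(s)e$, and write the position of the particle of $\Gamma$ on this ray as $Rr_\Gamma(s)e$. Both $r$ and $r_\Gamma$ solve
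\[
r'=r+k\,u(Rre)\cdot e .
\]
By \eqref{U0} and \eqref{b1}, the $r$-derivative of the right side is at least $1-Cd$. Hence
\[
r-r_\Gamma\ls e^{(s-s_1)/2}\quad(s\le s_1),\qquad r\ge\max\{2,e^{(s-s_1)/2}\}\quad(s\ge s_1).
\]

For $s\le s_1$, estimate \eqref{b1} and Morrey's inequality show that the values of $kR\dv u$ at the two particles differ by $O(d\,(r-r_\Gamma)^{1/2})$. So their values of $\log\rho$ at time $s_1$ differ by at most $C_K$.

For $s\ge s_1$, estimates \eqref{far} and \eqref{odd} give
\[
|(\log\rho)'|\ls r^{-3/2}+[\hat w]_2,\qquad|(\log(Rr))'|\ls r^{-1/2}
\]
along the path. Both integrals over $(s_1,\infty)$ are bounded uniformly in $s_1$.

The particle thus ends at a distance from the origin comparable to $R(s_1)$. Its final density is comparable to that of the particle of $\Gamma$ at time $s_1$. The end point depends continuously on $s_1$, so every point of the ray near the origin arises in this way. Assertion (3) now follows from (2).
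\end{proof}

\appendix

\section{Korn's inequality and elliptic estimates}

\subsection{Korn's inequality}

Since $\mu'=0$ is allowed, we need the trace-free form of the inequality, as in \cite{JTW}.

\begin{lem}\label{korn}
Every $\phi\in\dot H^1(E_\eta)$ has an extension $\tilde\phi\in\dot H^1(\mathbb R^3)$ with
\[
\|\tilde\phi\|_{L^6}^2+\|\nab\tilde\phi\|_{L^2}^2\ls\int_{E_\eta}\SS(\phi):\nab\phi .
\]
\end{lem}

\begin{proof}
The integrand dominates $|e^0(\phi)|^2$, where $e^0$ is the trace-free symmetric gradient. First let $\eta=0$ and $A=\{1<|y|<2\}$. By \cite{Da}, $\|\phi\|_{H^1(A)}\ls\|\phi\|_{L^2(A)}+\|e^0(\phi)\|_{L^2(A)}$. By compactness there is a conformal Killing field $\psi$, which is a polynomial, such that $\|\phi-\psi\|_{H^1(A)}\ls\|e^0(\phi)\|_{L^2(A)}$.

We extend $\phi-\psi$ into the unit ball and add $\psi$. The resulting field satisfies $\|e^0(\tilde\phi)\|_{L^2}\ls\|e^0(\phi)\|_{L^2}$. On $\mathbb R^3$, integration by parts gives $\|\nab\tilde\phi\|_{L^2}^2\le2\|e^0(\tilde\phi)\|_{L^2}^2$.

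For small $\eta$, composition with $\Theta$ changes $e^0(\phi)$ by $O(\delta)|\nab\phi|$, and this error can be absorbed. The extension then exists because $E_\eta$ is uniformly Lipschitz.
\end{proof}

\subsection{Local estimates}\label{app_ell}

Let $Q\subset Q^*$ be either the sets $E_\eta\cap B_3\subset E_\eta\cap B_6$, or concentric balls of radii $\frac12$ and $1$, possibly intersected with $R^{-1}\OO$. Suppose that $V\in H^1(Q^*)$ solves $\dv(\SS(V)-F)+f=0$ weakly. Suppose also that $(\SS(V)-F)n=0$ on $\p E_\eta$ in the first case, and that $V=0$ on $R^{-1}\p\OO$ in the second. Then
\begin{align}
\|\nab V\|_{L^6(Q)}&\ls\|F\|_{L^6(Q^*)}+\|f\|_{L^2(Q^*)}+\|\nab V\|_{L^2(Q^*)},\label{loc1}\\
\|\nab^2V\|_{L^6(Q)}&\ls\|F\|_{W^{1,6}(Q^*)}+\|f\|_{L^6(Q^*)}+\|\nab V\|_{L^6(Q^*)}.\label{loc2}
\end{align}
For smooth boundaries these are the classical $L^p$ estimates for elliptic systems \cite{ADN}, in weak and strong form. The complementing condition follows from Lemma \ref{korn}. For $\eta\ne0$, the pullback by $\Theta$ perturbs the coefficients by $O(\delta)$ in $W^{1,6}$. The estimates persist because $W^{1,6}$ functions are multipliers of both $L^6$ and $W^{1,6}$.

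\section{Uniqueness}

\begin{prop}\label{uniq}
Any strong solution with the data of Theorem \ref{main} agrees with the solution of Theorem \ref{fix} on their common interval of existence.
\end{prop}

\begin{proof}
Suppose that two solutions agree at a time $t_0$. It suffices to show that they agree slightly longer. We freeze $R=R(t_0)$, write $h_i=R(1+\eta_i)$ without a condition on the mean, and pull both solutions back to $E^R$. In this proof constants may depend on the solutions, and a bar denotes the difference of corresponding quantities. Put
\[
\cD^2=\|\bar u\|_{L^2}^2+\|\bar\rho\|_{L^2}^2+\|\bar h\|_{H^1(S)}^2,\qquad\cB=\|\bar u\|_{H^1},
\]
and
\[
m=1+\sum_i\big(\|\hat u_i\|_{W^{2,6}}+\|\p_t\hat u_i\|_{L^6}+\|h_i\|_3+\|\p_th_i\|_2\big)\in L^2_t .
\]

The kinematic conditions give
\begin{equation}\label{dk}
\bar u\cdot N_1=\p_t\bar h+\tau\cdot\nab_S\bar h+\varphi\bar h,
\end{equation}
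where $\tau$ and $\varphi$ are bounded and have $C^1$ norm $O(m)$. Thus $\|\p_t\bar h\|_{L^2}\ls\cB+\cD$. The operator $\EE$ maps $L^2(S)$ to $L^3$ and $H^1(S)$ to $W^{1,3}$. So $\|\nab\bar\Theta\|_{L^3}\ls\cD$, and the transport velocities $W_i=(\nab\Theta_i)^{-1}(\hat u_i/R-\p_t\Theta_i)$ satisfy $\|\bar W\|_{L^3}\ls\cB+\cD$. Each $W_i$ is bounded, is tangent to the boundary, and has Lipschitz norm $O(m)$.

We test the difference of the continuity equations with $\bar\rho$, and the difference of the momentum equations with $\bar u$. Since $\nab\hat\rho_i\in L^\infty_tL^6$, H\"older's inequality bounds all bulk errors by $Cm\cD(\cD+\cB)$. What remains is the capillary term
\[
\int_S(h_1^2H_1N_1-h_2^2H_2N_2)\cdot\bar u=\int_S\overline{h^2H}\ \bar u\cdot N_1+O(m\cD\cB).
\]

The function $h^2H$ is the first variation of $\int_Sh(h^2+|\nab_Sh|^2)^{1/2}$, whose integrand is strictly convex in $\nab_Sh$. Hence
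\[
\overline{h^2H}=-\dv_S(\mathcal Q\nab_S\bar h)+O(m\cD)\quad\text{in }L^2(S).
\]
Here $\mathcal Q$ is symmetric and uniformly positive, with $|\nab_S\mathcal Q|+|\p_t\mathcal Q|\ls m$. Using \eqref{dk} and integrating by parts, we find that the capillary term equals
\[
\frac12\frac d{dt}\int_S\mathcal Q\nab_S\bar h\cdot\nab_S\bar h+O\big(m\cD(\cD+\cB)\big).
\]
The viscous term controls $\cB^2$ by Lemma \ref{korn}. We obtain an energy $\mathcal Y$, comparable to $\cD^2$, with $\mathcal Y'\ls m^2\mathcal Y$ and $\mathcal Y(t_0)=0$. Gronwall's inequality finishes the proof.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ADN} S. Agmon, A. Douglis, L. Nirenberg. Estimates near the boundary for solutions of elliptic partial differential equations satisfying general boundary conditions II. \emph{Comm. Pure Appl. Math.} 17 (1964).

\bibitem{B} J. T. Beale. Large-time regularity of viscous surface waves. \emph{Arch. Rational Mech. Anal.} 84 (1984).

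\bibitem{CCFGG} A. Castro, D. C\'ordoba, C. Fefferman, F. Gancedo, J. G\'omez-Serrano. Splash singularities for the free boundary Navier--Stokes equations. \emph{Ann. PDE} 5 (2019).

\bibitem{CS} D. Coutand, S. Shkoller. On the splash singularity for the free-surface of a Navier--Stokes fluid. \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 36 (2019).

\bibitem{Cr} D. G. Crowdy. An elliptical-pore model for late-stage planar viscous sintering. \emph{J. Fluid Mech.} 501 (2004).

\bibitem{Da} S. Dain. Generalized Korn's inequality and conformal Killing vectors. \emph{Calc. Var. Partial Differential Equations} 25 (2006).

\bibitem{DG} G. Da Prato, P. Grisvard. Sommes d'op\'erateurs lin\'eaires et \'equations diff\'erentielles op\'erationnelles. \emph{J. Math. Pures Appl.} 54 (1975).

\bibitem{Do} G. Dore. $L^p$ regularity for abstract differential equations. In \emph{Functional Analysis and Related Topics, 1991}, Lecture Notes in Math. 1540, Springer, 1993.

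\bibitem{FK} S. Filippas, R. V. Kohn. Refined asymptotics for the blowup of $u_t-\Delta u=u^p$. \emph{Comm. Pure Appl. Math.} 45 (1992).

\bibitem{F} J. Frenkel. Viscous flow of crystalline bodies under the action of surface tension. \emph{J. Phys. (USSR)} 9 (1945).

\bibitem{GG} Y. Giga, Z. Gu. On existence of a collapsed bubble with surface tension in viscous incompressible fluid. arXiv:2606.31266.

\bibitem{H} D. Hoff. Global solutions of the Navier--Stokes equations for multidimensional compressible flow with discontinuous initial data. \emph{J. Differential Equations} 120 (1995).

\bibitem{HS} D. Hoff, J. Smoller. Non-formation of vacuum states for compressible Navier--Stokes equations. \emph{Comm. Math. Phys.} 216 (2001).

\bibitem{Hop} R. W. Hopper. Plane Stokes flow driven by capillarity on a free surface. Part 2. Further developments. \emph{J. Fluid Mech.} 230 (1991).

\bibitem{HL} X. Huang, B. Li. Sharp sign criterion for global existence and blow-up of strong solutions with arbitrarily large initial data in the 3D spherically symmetric compressible Navier--Stokes equations. arXiv:2609.11304.

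\bibitem{JTW} J. Jang, I. Tice, Y. Wang. The compressible viscous surface-internal wave problem: local well-posedness. \emph{SIAM J. Math. Anal.} 48 (2016).

\bibitem{JTW2} J. Jang, I. Tice, Y. Wang. The compressible viscous surface-internal wave problem: stability and vanishing surface tension limit. \emph{Comm. Math. Phys.} 343 (2016).

\bibitem{KS} A. V. Kazhikhov, V. V. Shelukhin. Unique global solution with respect to time of initial-boundary value problems for one-dimensional equations of a viscous gas. \emph{J. Appl. Math. Mech.} 41 (1977).

\bibitem{LY} T. Luo, S. Yang. Cavity collapse and kinetic energy concentration in three-dimensional free-boundary Euler flow. arXiv:2610.23605.

\bibitem{Lu} A. I. Lur'e. \emph{Three-Dimensional Problems of the Theory of Elasticity}. Interscience, 1964.

\bibitem{MRRS} F. Merle, P. Rapha\"el, I. Rodnianski, J. Szeftel. On the implosion of a compressible fluid II: singularity formation. \emph{Ann. of Math.} 196 (2022).

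\bibitem{NP} A. Novotn\'y, M. Pokorn\'y. Continuity equation and vacuum regions in compressible flows. arXiv:1902.03329.

\bibitem{P} A. Prosperetti. Viscous effects on perturbed spherical flows. \emph{Quart. Appl. Math.} 34 (1977).

\bibitem{ST} V. A. Solonnikov, A. Tani. Free boundary problem for a viscous compressible flow with a surface tension. In \emph{Constantin Carath\'eodory: An International Tribute}, World Scientific, 1991.

\bibitem{XY} Z. Xin, H. Yuan. Vacuum state for spherically symmetric solutions of the compressible Navier--Stokes equations. \emph{J. Hyperbolic Differ. Equ.} 3 (2006).

\bibitem{VT} \emph{A sharp viscosity threshold for three-dimensional radial compressible flow with $H^3$ data}. arXiv:2612.27118.

\end{thebibliography}

\end{document}
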